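# The Burgess exponent 1/4 for progressions of every rank in every finite field, and for sums of two sets of small doubling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alsetri and Shao proved that character sums cancel on proper generalized arithmetic progressions of rank 2 in $\mathbb F_p$ of size at least $p^{1/4+\varepsilon}$. We reach the exponent $1/4$ for every rank and in every finite field, with an arbitrary polynomial phase, and we identify the main term caused by subfields. In particular, this covers all boxes of volume at least $p^{n(1/4+\varepsilon)}$ in $\mathbb F_{p^n}$, which was known only for $n\le 3$. We also prove the Paley graph conjecture for sets $X,Y\subset\mathbb F_p$ of bounded doubling with $|X||Y|\ge p^{1/2+\varepsilon}$. For sets of equal size, this lowers the known threshold from $p^{1/3}$ to $p^{1/4}$.

## 1. Introduction

Throughout, $F=\mathbb F_q$ with $q=p^n$, and $\chi$ is a nontrivial multiplicative character of $F$, with $\chi(0)=0$. We write $e(x)=e^{2\pi i x}$ and $[H]=\{1,\dots,H\}$. The symbols $\mathbb E$ and $\mathbb P$ denote uniform averages and probabilities.

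A *box* is a set $I=[H_1]\times\dots\times[H_d]$. A *generalized arithmetic progression* (GAP) of rank $d$ is a set
$$A=\{a(\mathbf x):\mathbf x\in I\},\qquad a(\mathbf x)=a_0+\phi(\mathbf x),\qquad \phi(\mathbf x)=a_1x_1+\dots+a_dx_d,$$
with $a_i\in F$. It is *proper* if $\phi$ is injective on $I$, that is, if $\ker\phi\cap(I-I)=\{0\}$. Properness forces $H_i\le p$.

### 1.1 Previous results

**Prime fields.** A power saving in $\sum_{x\in A}\chi(x)$ for $|A|\ge p^{1/4+\varepsilon}$ is due to Burgess [2] for $d=1$ and to Alsetri and Shao [1] for $d=2$. For general $d$, Chang [3] obtained the exponent $2/5$. This was lowered to $1/3$ by Volostnov [21] and Schoen and Shkredov [17]. Alsetri and Shao conjectured a multiplicative energy bound that would give $1/4$ in every rank.

Very recently, Lewko [15] proved that $M$ points and $N$ lines in characteristic $p$ have $O((MN)^{2/3}+M+N+MN/p)$ incidences. Miao and Xie [16] independently obtained a similar estimate. By the argument of Elekes and Ruzsa [6], this implies the conjectured energy bound, and hence the exponent $1/4$ in every fixed rank when $q=p$. I have not seen this deduction in print, but I count it as part of the state of the art. It fails for all $n\ge2$, because the term $MN/p$ involves $p$ rather than $q$.

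**Extension fields.** Here the principal case studied has been that of boxes in $F$: $d=n$, and $a_1,\dots,a_n$ is a basis over $\mathbb F_p$. Order the sides so that $H_1\ge\dots\ge H_n$. Subject to the necessary provisos about subfields, cancellation is known when:

- $|A|\ge q^{2/5+\varepsilon}$ (Chang [3]);
- every $H_i\ge p^{1/4+\varepsilon}$ (Konyagin [14]);
- $|A|\ge q^{1/4+\varepsilon}$ and $n\in\{2,3\}$ (Gabdullin [9]);
- $H_1H_2H_n^{\,n-2}\ge q^{1/4+\varepsilon}$ (Chattopadhyay [4], 2026).

For polynomial phases on intervals and cubes, see [11, 13].

**Bilinear sums.** The Paley graph conjecture predicts a power saving in $\sum_{x\in X,y\in Y}\chi(x+y)$ for all $X,Y\subset\mathbb F_p$ of size at least $p^\varepsilon$. For two sets of bounded doubling, Volostnov [21] proved this when $|X|,|Y|>p^{1/3+\varepsilon}$. Schoen and Shkredov [17] obtained cancellation when
$$|X|>p^\varepsilon,\qquad |Y|>p^{1/3+\varepsilon},\qquad |X||Y|^2>p^{1+\varepsilon},$$
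and they also allow the doubling constants to grow. For bounded doubling, the counting estimate behind the exponent $1/3$ is already sharp up to a logarithm. Inserting a better incidence theorem into those proofs therefore does not lower the exponent.

### 1.2 New results

Let $\mathcal F_\chi$ be the union of the subfields $E\subset F$ such that $\chi$ is trivial on $E^\times$. It is empty when $q=p$.

**Theorem 1.** *Let $\varepsilon>0$. Let $A\subset\mathbb F_q$ be a proper GAP of rank $d$ with $|A|\ge q^{1/4+\varepsilon}$, numbered so that $H_1$ is its longest side. Let $P\in\mathbb R[x_1,\dots,x_d]$ have total degree at most $k$, and put $m=d+2k^2$. Then*
$$\Bigg|\sum_{\substack{\mathbf x\in I\\ a(\mathbf x)\notin a_1\mathcal F_\chi}}\chi(a(\mathbf x))\,e(P(\mathbf x))\Bigg|\le 10^m\,q^{-\varepsilon^2/(2000m)}\,|A|.$$

Since $\chi=\chi(a_1)$ on $a_1\mathcal F_\chi\setminus\{0\}$, the case $k=0$ is an asymptotic formula:
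$$\sum_{x\in A}\chi(x)=\chi(a_1)\,\big|(A\cap a_1\mathcal F_\chi)\setminus\{0\}\big|+O\big(10^d q^{-\varepsilon^2/(2000d)}|A|\big).$$

- The subfields of index at least 4 contain at most $nq^{1/4}$ elements in total, and $n<4d$. So the main term can be dropped unless $\chi$ is trivial on a subfield of index 2 or 3.
- The case $q=p$, $d=2$, $k=0$ is the main theorem of [1].
- The case $d=n$ extends Gabdullin's theorem to every $n$. It lowers Chang's $2/5$ to $1/4$ and removes the shape conditions of [4, 14].
- The rank and the degree $n$ need not be fixed. The formula is nontrivial for $d\le c\,\varepsilon\sqrt{\log q}$, with $c>0$ absolute.

The second theorem is new already in prime fields.

**Theorem 2.** *For all $K\ge1$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose that $X,Y\subset\mathbb F_p$ satisfy*
$$|X+X|\le K|X|,\qquad |Y+Y|\le K|Y|,\qquad |X|,|Y|\ge p^\varepsilon,\qquad |X||Y|\ge p^{1/2+\varepsilon}.$$
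*Then, for all complex weights with $|\alpha(x)|,|\beta(y)|\le1$,*
$$\sum_{x\in X}\sum_{y\in Y}\alpha(x)\beta(y)\chi(x+y)\ll_{K,\varepsilon}p^{-\delta}|X||Y|.$$

This range of sizes strictly contains those of [17, 21]. For dense subsets of two intervals it goes back to Friedlander and Iwaniec [8]. Taking $Y=-X$ shows that a clique of bounded doubling in the Paley graph has at most $p^{1/4+o(1)}$ vertices.

Lowering the $1/4$ in Theorem 1, or the $1/2$ in Theorem 2, would improve Burgess's range for arbitrary intervals. The constants in the savings have not been optimized, and they are weaker than those known in some special cases.

### 1.3 Method

We use Burgess's shifts [2], together with the lattices that Konyagin [14] attached to ratios, which also appear in [1, 4, 9]. The main new point is that no energy estimate is needed. Burgess's argument only requires that a random ratio rarely lands in a given set of about $q^{1/2}$ elements, and this follows from a scaling argument (Lemma 3). Subfields are handled by Lemma 4. No incidence theorem is used.

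We use the Schwartz–Zippel lemma and the following three published results. The last two are needed only for Theorem 2.

**(W) Weil's bound, in Katz's form [12].** Let $G$ be a finite field and $B$ a finite product of finite extension fields of $G$. Suppose $B=G[\xi]$, and let $\psi$ be a nontrivial character of $B^\times$, extended by zero. Then
$$\Big|\sum_{g\in G}\psi(g+\xi)\Big|\le(\dim_GB-1)|G|^{1/2}.$$

**(L) Lattice points** ([19, Exercise 3.5.6], also stated in [1, §2]). If a lattice $\Lambda\subset\mathbb R^N$ has successive minima $\mu_1\le\dots\le\mu_N$ with respect to a symmetric convex body $D$, then $|\Lambda\cap D|\ll_N\prod_j\max(1,1/\mu_j)$.

**(F) Freiman's theorem in $\mathbb F_p$** ([10], with properness from [20, Corollary 1.18]). If $X\subset\mathbb F_p$ and $|X+X|\le K|X|$, then $X$ lies in a proper GAP of rank $O_K(1)$ and size $O_K(|X|)$.

## 2. Two lemmas

The first lemma says that a small family of almost disjoint lattices cannot cover much of a box, even after each lattice is translated.

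**Lemma 3.** *Let $T\ge N\ge1$, and let $I\subset\mathbb Z^N$ be a box with all sides $H_i\ge T$. Let $(\Gamma_z)_{z\in\mathcal Z}$ be a finite family of subgroups of $\mathbb Z^N$, each of finite index at least $\rho$. Suppose that a subgroup $\Gamma_*$ contains $\Gamma_z\cap\Gamma_{z'}$ whenever $z\ne z'$, and put $\nu=|\Gamma_*\cap(I-I)|$. Then, for any cosets $C_z$ of $\Gamma_z$,*
$$\frac1{|I|}\sum_{z\in\mathcal Z}|C_z\cap I|\le\frac{9^N}{T}+(3T)^N|\mathcal Z|\Big(\frac{\nu}{|I|}+\frac1\rho\Big).$$

*Proof.* Let $D=\prod_i(-H_i,H_i)\subset\mathbb R^N$, and give $\mathbb R^N$ the norm whose open unit ball is $D$. Then $D\cap\mathbb Z^N=I-I$ and $\operatorname{vol}D=2^N|I|$. Subtracting a point of $C_z\cap I$, if there is one, shows that $|C_z\cap I|\le|\Gamma_z\cap D|$.

Suppose first that $\Gamma_z\cap D$ spans $\mathbb R^N$. Rounding coordinates in a basis taken from $\Gamma_z\cap D$ shows that $\Gamma_z+\frac N2D=\mathbb R^N$. Hence $\frac N2D$ contains a measurable fundamental domain for $\Gamma_z$, whose volume is at least $\rho$. Its translates by the points of $\Gamma_z\cap D$ are disjoint and lie in $(1+\frac N2)D$. Therefore
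$$|\Gamma_z\cap D|\le(N+2)^N|I|/\rho\le(3T)^N|I|/\rho.$$

Otherwise, $\Gamma_z\cap D$ lies in a hyperplane through the origin. Choose a maximal subset of $\Gamma_z\cap D$ with mutual distances at least $1/T$. Comparing volumes of balls inside the hyperplane shows that this subset has at most $(2T+1)^{N-1}$ points. By maximality, every point of $\Gamma_z\cap D$ differs from one of them by an element of $\Gamma_z\cap T^{-1}D$. Thus
$$|\Gamma_z\cap D|\le(3T)^{N-1}|\Gamma_z\cap T^{-1}D|.$$
A vector outside $\Gamma_*$ belongs to at most one $\Gamma_z$, so
$$\sum_{z\in\mathcal Z}|\Gamma_z\cap T^{-1}D|\le|\mathcal Z|\nu+\prod_i\Big(\frac{2H_i}T+1\Big)\le|\mathcal Z|\nu+\Big(\frac3T\Big)^N|I|.$$
Adding the contributions of the two kinds of $z$ proves the lemma. ∎

In an extension field, the indices of our lattices will be numbers of the form $|xV+yV|$. The next lemma computes their generic value. It is an analogue of the formula in [5] for the dimension of the amoeba of a linear space, and its proof uses a classical observation of Flanders [7]. For a subfield $G$, write $GV$ for the $G$-linear span of $V$.

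**Lemma 4.** *Suppose $p>n^2$, and let $V\ne0$ be an $\mathbb F_p$-subspace of $F$. Then there are a subfield $G\subset F$ and elements $x,y\in V$ such that*
$$|xV+yV|=|GV|^2/|G|.$$

*Proof.* For each subfield $G$ and each $x,y\in V$, consider the $G$-linear map
$$R_G(x,y):GV\oplus GV\to F,\qquad (v,w)\mapsto yv-xw.$$
Let $b_1,\dots,b_s$ be a basis of $V$. After choosing $G$-bases, form the matrix of linear forms
$$\sum_i\big(X_iR_G(b_i,0)+Y_iR_G(0,b_i)\big).$$
Let $l_G$ be its rank over the field $G(\mathbf X,\mathbf Y)$, so that $1\le l_G\le n$. Choose a nonzero minor of order $l_G$.

There are at most $n$ subfields, so the product of these minors is a nonzero polynomial of degree at most $n^2<p$. It does not vanish on all of $\mathbb F_p^{2s}$. We can therefore fix $x,y\in V$ such that $R_G(x,y)$ has rank $l_G$ *for every subfield $G$ simultaneously*. In particular, $(x,y)\ne(0,0)$.

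Put $U=xV+yV$, and now let $G=\{g\in F:gU\subset U\}$. This is a subring of $F$ containing 1, hence a subfield. Put $R=R_G(x,y)$. Its image is $xGV+yGV=GU=U$.

Let $x',y'\in V$ and $R'=R_G(x',y')$. We claim that $R'(\ker R)\subset U$. The pencil $R+tR'$ is a specialization of the matrix of linear forms above, so its rank over $G(t)$ is at most $l=l_G$. Choose bases in which $R$ has an $l\times l$ identity block in the upper left corner and zeros elsewhere. For $i,j>l$, the minor of $R+tR'$ on rows $1,\dots,l,i$ and columns $1,\dots,l,j$ vanishes identically. Its coefficient of $t$ is $R'_{ij}$. So the lower right block of $R'$ is zero, which proves the claim.

Every element of $\ker R$ has the form $(gx,gy)$ with $g\in F$. By the claim, $g(y'x-x'y)\in U$ for all $x',y'\in V$. This says that $gU\subset U$, so $g\in G$. Hence $\ker R=G\cdot(x,y)$, and $|U|=|GV|^2/|G|$. ∎

## 3. Parameters and exceptional sets

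In this section, $0<\varepsilon\le1$, and $m\ge1$, $k\ge0$ are integers with $2k^2<m$ and $n\le4m$. Put
$$\eta=\frac{\varepsilon}{50m},\qquad T=\lfloor q^\eta\rfloor,\qquad r=\lceil2/\eta\rceil,\qquad\lambda=q^{-\varepsilon^2/(2000m)},$$
and assume that $\lambda\le10^{-m}$.

We have $r\le101m/\varepsilon$ and $q^{\eta/2}=\lambda^{-20/\varepsilon}\ge10^{20m/\varepsilon}$. It follows that $T\ge100^mr^2q^{\eta/2}$. From this and the definitions we obtain
$$T^m\le q^{\varepsilon/50},\qquad T^3\le q^{1/(4m)}\le p,\qquad\lambda^{-2r}\le q^{0.101\varepsilon},\tag{1}$$
$$100^m/T\le\lambda,\qquad(r^2/T)^r\le1/q,\qquad T>\max(5r^2,\,3rn,\,n^2).\tag{2}$$

**Shifts.** Let $I\subset\mathbb Z^N$ be a box, with $N\le4m$. Call $\mathbf h\in\mathbb Z^N$ *admissible* if $|h_i|\le H_i/T$ for all $i$. For admissible $\mathbf h$ and any $f:\mathbb Z^N\to\mathbb C$ with $|f|\le1$,
$$\big|\mathbb E_{\mathbf x\in I}f(\mathbf x+\mathbf h)-\mathbb E_{\mathbf x\in I}f(\mathbf x)\big|\le2N/T\le\lambda.\tag{3}$$

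Call $I$ *long* if all $H_i\ge T^3$. For a long box, let $I^\flat$ be the box with sides $\lfloor H_i/T^2\rfloor$. These sides are at least $T$, and
$$|I^\flat|\ge T^{-3N}|I|,\qquad I^\flat\subset(I-I)\setminus\{0\},\qquad I^\flat-I^\flat\subset I-I.$$
The shift $t\mathbf y$ is admissible for all $t\in[T]$ and $\mathbf y\in I^\flat$.

**Exceptional sets.** Define
$$M(u)=\sup_{Q\in\mathbb R[t],\ \deg Q\le k}\big|\mathbb E_{t\in[T]}\chi(u+t)e(Q(t))\big|,\qquad M'(u,v)=\big|\mathbb E_{t\in[T]}\chi(u+t)\overline\chi(v+t)\big|,$$
$$\mathcal B=\{u\in F:M(u)>2\lambda\},\qquad\mathcal B'=\{(u,v)\in F^2:M'(u,v)>\lambda\}.$$

The next lemma is the usual moment estimate, carried out on cosets of a subfield. The discretization of the phase follows [11].

**Lemma 5.**

(i) *If $G$ is a subfield, $\theta\in F$, and $\chi$ is nontrivial on $G(\theta)^\times$, then*
$$|\mathcal B\cap(\theta+G)|\le q^{\varepsilon/8}|G|^{1/2}.$$
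*In particular, $|\mathcal B|\le q^{1/2+\varepsilon/8}$.*

(ii) *$|\mathcal B'|\le q^{1+\varepsilon/8}$.*

*Proof.* For $\mathbf t\in[T]^{2r}$, put
$$S(\mathbf t)=\sum_{u\in\theta+G}\ \prod_{i=1}^r\chi(u+t_i)\overline\chi(u+t_{r+i}).$$
If no value occurs exactly once in $\mathbf t$, then $\mathbf t$ takes at most $r$ values. The proportion of such tuples is at most $(r^2/T)^r\le1/q$.

For any other $\mathbf t$, let $s_1,\dots,s_l$ be its distinct values. Put $E=G(\theta)$, $B=E^l$ and $\xi=(\theta+s_j)_{j\le l}$. Each $\theta+s_j$ generates $E$ over $G$. Their traces to $G$ are distinct, because $[E:G]\le n<p$ and $T\le p$. Their minimal polynomials are therefore distinct, and $B=G[\xi]$ by the Chinese remainder theorem.

We have $S(\mathbf t)=\sum_{g\in G}\psi(g+\xi)$, where $\psi(\mathbf b)=\prod_j\chi(b_j)^{e_j}$ on $B^\times$ for certain integers $e_j$. Some $e_j$ equals $\pm1$, so $\psi$ is nontrivial. By (W), $|S(\mathbf t)|\le2rn|G|^{1/2}$.

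(i) For each fixed $Q$, expanding the power gives
$$\sum_{u\in\theta+G}\big|\mathbb E_t\chi(u+t)e(Q(t))\big|^{2r}\le\mathbb E_{\mathbf t}|S(\mathbf t)|\le1+2rn|G|^{1/2}\le T|G|^{1/2}.$$
The constant term of $Q$ is irrelevant. For $1\le j\le k$, round the coefficient of $t^j$, modulo 1, to the nearest multiple of $T^{-j-1}$. This changes the average over $t$ by at most $\pi k/T\le\lambda$. There are $T^{k(k+3)/2}\le T^{2k^2}$ rounded polynomials, and for each $u\in\mathcal B$ one of them gives an average of modulus greater than $\lambda$. By (1),
$$|\mathcal B\cap(\theta+G)|\le T^{2k^2+1}\lambda^{-2r}|G|^{1/2}\le q^{0.121\varepsilon}|G|^{1/2}.$$

(ii) Take $G=F$. Then
$$\sum_{u,v\in F}M'(u,v)^{2r}=\mathbb E_{\mathbf t}|S(\mathbf t)|^2.$$
In this case $\dim_GB\le2r$, so the right side is at most $q+4r^2q\le Tq$. Hence $|\mathcal B'|\le Tq\lambda^{-2r}\le q^{1+0.121\varepsilon}$. ∎

## 4. Proof of Theorem 1

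Since $q^{1/4+\varepsilon}\le|A|\le\min(q,p^d)$, we have $\varepsilon<1$ and $n<4d\le4m$. The theorem is trivial if $\lambda>10^{-m}$, so we may use Section 3. We will show that the sum is at most $8\lambda|A|$ in modulus.

### Step 1. Reductions

Dividing by $a_1$, we may assume that $a_1=1$. By (1), $H_1\ge|A|^{1/d}\ge T^3$.

Fix the values of all variables $x_i$ with $H_i<T^3$. This partitions $A$ into proper GAPs with long boxes, and on each of them the phase still has degree at most $k$. It suffices to treat one such piece. We keep the parameters of Section 3 and reuse the letters $A,I,d,\phi,a_0$ for the piece. Thus $I$ is long, $a_1=1$, $d\le m$, and
$$|A|\ge q^{1/4+\varepsilon}T^{-3m}\ge q^{1/4+0.94\varepsilon}.\tag{4}$$

Let $V=\phi(\mathbb Z^d)$, which is an $\mathbb F_p$-subspace containing 1. Consider a subfield $E$ on which $\chi$ is trivial.

- If $V\subset E$, then either $A\subset E$ or $A\cap E=\emptyset$. In the first case the sum in the theorem is empty, and we are done.
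- If some $a_i\notin E$ with $i\ge1$, then each line of $I$ in the $i$th direction has at most one point mapping into $E$. Hence $|A\cap E|\le|A|/T$.

We may therefore assume that
$$|A\cap\mathcal F_\chi|\le n|A|/T\le\lambda|A|.\tag{5}$$
It remains to prove that
$$\Sigma:=\mathbb E_{\mathbf x\in I}\,\chi(a(\mathbf x))e(P(\mathbf x))$$
satisfies $|\Sigma|\le7\lambda$.

By (1) and (2), $p>n^2$. Let $G$ be the subfield that Lemma 4 provides for $V$, and put $\rho=|GV|^2/|G|$.

### Step 2. The case $\rho\le q^{1/2+\varepsilon}$

Apply (3) with the shifts $(t,0,\dots,0)$, and average over $t\in[T]$. This gives
$$|\Sigma|\le\lambda+\mathbb E_{u\in A}M(u)\le3\lambda+|A\cap\mathcal B|/|A|.$$

Since $1\in V$, the set $a_0+GV$ is a union of $|GV|/|G|$ cosets of $G$, and it contains $A$. If one of these cosets contains an element $\theta\notin\mathcal F_\chi$, then $\chi$ is nontrivial on $G(\theta)^\times$, so Lemma 5(i) applies to that coset. Using (4),
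$$|(A\setminus\mathcal F_\chi)\cap\mathcal B|\le\frac{|GV|}{|G|}\,q^{\varepsilon/8}|G|^{1/2}=q^{\varepsilon/8}\rho^{1/2}\le q^{1/4+5\varepsilon/8}\le\lambda|A|.$$
Together with (5), this gives $|\Sigma|\le5\lambda$.

### Step 3. The case $\rho>q^{1/2+\varepsilon}$

By properness, $\phi(\mathbf y)\ne0$ for $\mathbf y\in I^\flat$. For uniformly random $(\mathbf x,\mathbf y)\in I\times I^\flat$, put
$$Z=a(\mathbf x)/\phi(\mathbf y).$$
Then $\chi(a(\mathbf x+t\mathbf y))=\chi(\phi(\mathbf y))\chi(Z+t)$, and $P(\mathbf x+t\mathbf y)$ has degree at most $k$ in $t$. Averaging (3) over the shifts $t\mathbf y$ gives
$$|\Sigma|\le\lambda+\mathbb E\,M(Z)\le3\lambda+\mathbb P(Z\in\mathcal B).\tag{6}$$

We first show that
$$\mathbb P\big(|V+ZV|<\rho\big)\le\lambda.\tag{7}$$
The number $|V+ZV|$ is the size of the image of the $\mathbb F_p$-linear map
$$V\oplus V\to F,\qquad(v,w)\mapsto\phi(\mathbf y)v-(a_0+\phi(\mathbf x))w.$$
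The matrix of this map is $R_0+R_1(\mathbf x,\mathbf y)$, where $R_0$ is constant and the entries of $R_1$ are linear forms over $\mathbb F_p$.

Write $\rho=p^l$. By Lemma 4, $l\le n$ and $R_1$ has rank $l$ at some point. So one of its minors of order $l$ is a nonzero polynomial. This polynomial is the homogeneous part of degree $l$ of the corresponding minor of $R_0+R_1$, which is therefore nonzero too. Each coordinate of $(\mathbf x,\mathbf y)$ is uniform on a set of at least $T$ distinct residues modulo $p$. By the Schwartz–Zippel lemma, the latter minor vanishes with probability at most $n/T\le\lambda$. This proves (7).

Now let $\mathcal Z=\{z\in\mathcal B:|V+zV|\ge\rho\}$. The pairs $(\mathbf x,\mathbf y)$ with $Z=z$ lie in a single coset of
$$\Gamma_z=\{(\mathbf x,\mathbf y)\in\mathbb Z^{2d}:\phi(\mathbf x)=z\phi(\mathbf y)\}.$$
This subgroup has index $|V+zV|$. For $z\ne z'$, the intersection $\Gamma_z\cap\Gamma_{z'}$ lies in $\Gamma_*=\ker\phi\times\ker\phi$. By properness, Lemma 3 applies to the box $I\times I^\flat$ with $\nu=1$.

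By (1) and (4),
$$|I||I^\flat|\ge|A|^2T^{-3d}\ge q^{1/2+\varepsilon},\qquad(3T)^{2d}\le T^{4m}\le q^{0.08\varepsilon}.$$
Lemmas 3 and 5(i) therefore give
$$\mathbb P(Z\in\mathcal Z)\le\frac{81^d}T+q^{0.08\varepsilon}\cdot q^{1/2+\varepsilon/8}\cdot2q^{-1/2-\varepsilon}\le3\lambda.$$
With (6) and (7), this yields $|\Sigma|\le7\lambda$. ∎

## 5. Proof of Theorem 2

The proof splits according to how many differences the two progressions share. If they share few, we use Cauchy–Schwarz and a two-variable Burgess argument, as in [3, 18]. If they share many, we shift both variables along a common difference and remove the weights by Fourier analysis, in the spirit of [8]. The two arguments turn out to have the same threshold.

### Set-up

By (F), and by extending the weights by zero, we may assume that $X$ and $Y$ are proper GAPs of rank at most $d=d(K)$. Note that $\varepsilon\le1$. We may also assume that $p$ is large in terms of $d$ and $\varepsilon$. Implied constants in this section may depend on $d$.

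Use Section 3 with $q=p$, $k=1$ and $m=3d$. Then
$$T^d\le p^{\varepsilon/150},\qquad9^{4d}/T\le\lambda,\qquad2^d(3T)^{4d}\le T^{9d}\le p^{0.06\varepsilon}.\tag{8}$$

As before, fix the variables whose sides are shorter than $T^3$. At least one variable survives in each GAP, because $|X|,|Y|\ge p^\varepsilon>T^{3d}$. It then suffices to prove that
$$\Sigma:=\mathbb E_{\mathbf x\in I_1,\,\mathbf y\in I_2}\,\alpha(\mathbf x)\beta(\mathbf y)\chi(s(\mathbf x,\mathbf y))\ll\lambda^{1/2},\qquad s(\mathbf x,\mathbf y)=c+\phi_1(\mathbf x)+\phi_2(\mathbf y).$$
Here $c\in\mathbb F_p$, and $I_i\subset\mathbb Z^{d_i}$ is a long box with $1\le d_i\le d$. The homomorphism $\phi_i:\mathbb Z^{d_i}\to\mathbb F_p$ is injective on $I_i$, and hence surjective. The weights are bounded by 1 and are taken to vanish outside the boxes. Finally,
$$|I_1||I_2|\ge p^{1/2+\varepsilon}T^{-6d}\ge p^{1/2+0.96\varepsilon}.\tag{9}$$

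Put $N=d_1+d_2$, and define
$$\Lambda=\{(\mathbf x,\mathbf y)\in\mathbb Z^N:\phi_1(\mathbf x)=\phi_2(\mathbf y)\},\qquad\nu_0=\big|\Lambda\cap\big((I_1-I_1)\times(I_2-I_2)\big)\big|.$$
By the symmetry $\mathbf y\mapsto-\mathbf y$, the number $\nu_0$ also counts the solutions of $\phi_1(\mathbf x)+\phi_2(\mathbf y)=0$ in the same set.

### Case 1: $\nu_0\le p^\varepsilon$

By Cauchy–Schwarz,
$$|\Sigma|^2\le\mathbb E_{\mathbf y,\mathbf y'\in I_2}\big|\mathbb E_{\mathbf x\in I_1}\chi(s(\mathbf x,\mathbf y))\overline\chi(s(\mathbf x,\mathbf y'))\big|.$$
Shift $\mathbf x$ by $t\mathbf w$, and average over $t\in[T]$ and $\mathbf w\in I_1^\flat$. By (3),
$$|\Sigma|^2\le\lambda+\mathbb E\,M'(Z)\le2\lambda+\mathbb P(Z\in\mathcal B'),\qquad Z=\Big(\frac{s(\mathbf x,\mathbf y)}{\phi_1(\mathbf w)},\frac{s(\mathbf x,\mathbf y')}{\phi_1(\mathbf w)}\Big).$$
Here $(\mathbf x,\mathbf y,\mathbf y',\mathbf w)$ is uniform in the box $\Omega=I_1\times I_2\times I_2\times I_1^\flat$. This box has dimension at most $4d$. By (8) and (9),
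$$|\Omega|\ge(|I_1||I_2|)^2T^{-3d}\ge p^{1+1.9\varepsilon}.$$

The points with $Z=(u,v)$ lie in a coset of the subgroup $\Gamma_{u,v}$ defined by
$$\phi_1(\mathbf x)+\phi_2(\mathbf y)=u\phi_1(\mathbf w),\qquad\phi_1(\mathbf x)+\phi_2(\mathbf y')=v\phi_1(\mathbf w).$$
This subgroup has index $p^2$, since $\phi_2$ is surjective. The subgroups belonging to two different pairs $(u,v)$ meet in the subgroup $\Gamma_*$ defined by
$$\phi_1(\mathbf w)=\phi_1(\mathbf x)+\phi_2(\mathbf y)=\phi_1(\mathbf x)+\phi_2(\mathbf y')=0.$$

For a point of $\Gamma_*\cap(\Omega-\Omega)$, properness gives $\mathbf w=0$, and there are $\nu_0$ choices of $(\mathbf x,\mathbf y)$. There are then at most $2^d$ choices of $\mathbf y'$, because $I_2-I_2$ is covered by $2^d$ translates of $I_2$, and $\phi_2$ is injective on each. So Lemma 3 applies with $\nu\le2^dp^\varepsilon$. Using Lemma 5(ii) and (8),
$$\mathbb P(Z\in\mathcal B')\le\lambda+p^{0.06\varepsilon}p^{1+\varepsilon/8}\big(p^{-1-0.9\varepsilon}+p^{-2}\big)\le3\lambda.$$
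Hence $|\Sigma|^2\le5\lambda$.

### Case 2: $\nu_0>p^\varepsilon$

*A progression of common differences.* Let $D\subset\mathbb R^N$ be the product of the intervals $[-H,H]$, where $H$ runs over the sides of $I_1\times I_2$. Let $\mu_1\le\dots\le\mu_N$ be the successive minima of $\Lambda$ with respect to $D$. Choose linearly independent vectors $\mathbf v_j\in\Lambda\cap\mu_jD$.

Let $l$ be the number of $j$ with $\mu_j\le1/(NT^3)$. For $j\le l$, put
$$L_j=\lfloor1/(NT^2\mu_j)\rfloor\ge T,$$
and let $J=[L_1]\times\dots\times[L_l]$. By (L),
$$\nu_0\ll T^{3N}|J|\le p^{0.04\varepsilon}|J|.\tag{10}$$
In particular $l\ge1$, since $p$ is large.

For $\mathbf w\in\mathbb Z^l$, write
$$\sum_{j\le l}w_j\mathbf v_j=(\omega_1(\mathbf w),\omega_2(\mathbf w)),\qquad b(\mathbf w)=\phi_1(\omega_1(\mathbf w))=\phi_2(\omega_2(\mathbf w)).$$
If $|w_j|\le L_j$ for all $j$, then $(\omega_1(\mathbf w),\omega_2(\mathbf w))\in T^{-2}D$. If in addition $b(\mathbf w)=0$, then properness gives $\omega_1(\mathbf w)=0$ and $\omega_2(\mathbf w)=0$, so $\mathbf w=0$. Thus $b$ does not vanish on $J$, and it vanishes on $J-J$ only at 0.

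*Removing the weights.* Put $T'=\lfloor T/2\rfloor$. Let $\alpha_t,\beta_t$, for $t\in[T']$, be any numbers of modulus at most 1. Write $\widehat\alpha(\theta)=\sum_t\alpha_te(-t\theta)$, and similarly for $\beta$. Then, for $u\in\mathbb F_p$,
$$\sum_{t_1,t_2\in[T']}\alpha_{t_1}\beta_{t_2}\chi(u+t_1+t_2)=\int_0^1\widehat\alpha(\theta)\widehat\beta(\theta)\sum_{t\in[T]}\chi(u+t)e(t\theta)\,d\theta.$$
By Cauchy–Schwarz and Parseval, this has modulus at most $T'\,T\,M(u)\le3T'^2M(u)$.

For $t_1,t_2\in[T']$ and $\mathbf w\in J$, the shift $(t_1\omega_1(\mathbf w),t_2\omega_2(\mathbf w))$ is admissible for $I_1\times I_2$. It adds $(t_1+t_2)b(\mathbf w)$ to $s(\mathbf x,\mathbf y)$. Average (3) over these shifts, and apply the preceding bound for each fixed $(\mathbf x,\mathbf y,\mathbf w)$. We obtain
$$|\Sigma|\le\lambda+3\,\mathbb E\,M(Z)\le7\lambda+3\,\mathbb P(Z\in\mathcal B),\qquad Z=\frac{s(\mathbf x,\mathbf y)}{b(\mathbf w)}.$$
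Here $(\mathbf x,\mathbf y,\mathbf w)$ is uniform in $\Omega=I_1\times I_2\times J$, a box of dimension at most $4d$.

*Counting.* The points with $Z=u$ lie in a coset of the subgroup $\Gamma_u$ defined by
$$\phi_1(\mathbf x)+\phi_2(\mathbf y)=u\,b(\mathbf w),$$
which has index $p$. The subgroups belonging to two different values of $u$ meet in the subgroup $\Gamma_*$ defined by
$$b(\mathbf w)=\phi_1(\mathbf x)+\phi_2(\mathbf y)=0.$$
This subgroup has exactly $\nu_0$ points in $\Omega-\Omega$. By (9) and (10),
$$\nu_0/|\Omega|\ll p^{-1/2-0.92\varepsilon}.$$
Lemma 3, Lemma 5(i) and (8) now give
$$\mathbb P(Z\in\mathcal B)\ll\lambda+p^{0.06\varepsilon}p^{1/2+\varepsilon/8}\big(p^{-1/2-0.92\varepsilon}+p^{-1}\big)\ll\lambda.$$
Hence $\Sigma\ll\lambda$.

In both cases $\Sigma\ll\lambda^{1/2}$. This proves Theorem 2 with $\delta=\varepsilon^2/(12000\,d(K))$. ∎
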